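\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\mom}{\mathbf{m}}
\newcommand{\J}{\mathcal{J}}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\title[Huovinen transforms on unrectifiable regular sets]
{Huovinen transforms can be bounded on purely unrectifiable regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the David--Semmes problem has a negative answer for the
kernel $z^k/|z|^{k+1}$ whenever $k\equiv3\pmod4$ is large: the singular
integral is $L^2$-bounded on a purely unrectifiable
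Ahlfors--David regular set. On this set the Mattila--Verdera averages
converge almost everywhere, while the principal values exist almost
nowhere.
\end{abstract}

\maketitle

\section{Introduction}

The relations between boundedness of singular integrals, their
convergence and rectifiability have a long history, see \cite{DS},
\cite{M1}, \cite{M2} and \cite{T}. Here we work in the plane with the
kernels
\begin{equation}\label{kernel}
K(z)=\frac{z^k}{|z|^{k+1}},\qquad k=1,3,5,\dots.
\end{equation}
Up to constant factors and complex conjugation, these are the only odd
kernels of homogeneity $-1$ which are multiplied by a scalar under each
rotation. For $k=1$ we have the Riesz kernel, that is, the conjugate of
the Cauchy kernel. For $k\ge3$ the corresponding operator is called the
Huovinen transform. Given a finite Borel measure $\mu$, put
$$
T_\epsilon f(x)=\int_{|x-y|\ge\epsilon}K(x-y)f(y)\,d\mu y,\qquad
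T^*f=\sup_{\epsilon>0}|T_\epsilon f|.
$$
We call $\mu$ regular (in the sense of Ahlfors and David) if
$r/C\le\mu(B(x,r))\le Cr$ for $x\in\spt\mu$ and $0<r<\diam(\spt\mu)$. A
set is purely unrectifiable if it meets every rectifiable curve in zero
length.

Mattila and Verdera \cite{MV} proved, for very general antisymmetric
kernels, that if $T^*$ is bounded in $L^2(\mu)$, then the operators
$T_\epsilon$ have a weak limit $T$, and for $f\in L^2(\mu)$ and $\mu$
almost all $z$,
\begin{equation}\label{averages}
Tf(z)=\lim_{r\to0}\frac1{\mu(B(z,r))}\int_{B(z,r)}\int_{\C\setminus
B(z,r)}K(x-y)f(y)\,d\mu y\,d\mu x.
\end{equation}
They were interested in the following questions about regular measures
and Riesz kernels. Does boundedness imply rectifiability? Does it imply
that the principal values $\lim_{\epsilon\to0}T_\epsilon f$ exist almost
everywhere? Does either conclusion follow from the convergence in
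\eqref{averages}? The first question is the David--Semmes problem. For
Riesz kernels it has a positive answer in dimension one \cite{MMV} and
in codimension one \cite{NTV}, and the recent preprint \cite{O} treats
the remaining dimensions.

The first two questions are equivalent for the kernels \eqref{kernel}.
Principal values exist on rectifiable sets, and Huovinen \cite{H1}
proved the converse for measures with positive lower and finite upper
density. Jaye and Merch\'an \cite{JM} replaced positive lower density by
positive upper density. Jaye and Nazarov \cite{JN1} found a purely
unrectifiable measure on which the operator with $k=3$ is bounded, and
Mateu and Prat \cite{MP} gave related examples in higher dimensions. The
measure of \cite{JN1} is not regular. At a sequence of scales it
approximates area measure better and better, and this is what makes the
errors summable. Jaye and Nazarov raised the problem of finding a
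regular example. Regular examples are known for other kernels: Huovinen
\cite{H2} used a real kernel which vanishes on the coordinate axes, and
David \cite{D} and Chousionis \cite{Ch} used kernels built to fit a
given self-similar set.

We show that for infinitely many of the kernels \eqref{kernel} all the
above questions have negative answers.

\begin{thm}\label{main}
There is $k_0$ such that the following holds for every $k\ge k_0$ with
$k\equiv3\pmod4$. There is a regular probability measure $\mu$ in the
plane, whose support is compact and purely unrectifiable, such that
$T^*1$ is bounded on $\spt\mu$ and $T^*$ is bounded in $L^2(\mu)$.
\end{thm}

\begin{thm}\label{pv}
The measure in Theorem~\ref{main} can be chosen so that $T1=0$. Thus for
$f=1$ the averages in \eqref{averages} tend to zero $\mu$ almost
everywhere. However, $\lim_{\epsilon\to0}T_\epsilon1(x)$ fails to exist
for $\mu$ almost all $x$.
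\end{thm}

In the terminology of \cite{JN2}, $\mu$ is a reflectionless measure. We
call $K\sigma=K*\sigma$ the field of $\sigma$. We shall construct a
Cantor set such that, on each of its cells, the field of the rest of the
measure has mean exactly zero. For this we must be able to divide a
cell, lying in an arbitrary weak outer field, into smaller cells which
are in equilibrium. Regularity requires that the densities of the cells
stay bounded above and below.

The division uses two devices. In Section~2 we put most of the mass near
a bounded number of heavy points. Their field oscillates rapidly and has
about $k^2$ zeros, which can hold light cells in place. By varying the
masses of the light cells we control some derivatives of the field at
the heavy points. In Section~3 we replace each heavy point by many
concentric rings of low density. This is possible because the field
there has been made almost constant. The starting point is that the
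field of a circle vanishes inside the circle, which for $k=3$ is the
cancellation behind the example of \cite{JN1}. In Section~4 we obtain a
family of Cantor sets depending on infinitely many parameters. In
Section~5 we choose all the parameters at once by the
Schauder--Tychonoff theorem. The limits of the method are discussed in
Section~6.

\section{Heavy points and traps}

We identify $\C$ with $\R^2$. Discs $B(z,r)$ are closed from now on. We
fix
$$q=201.$$
For a real compactly supported distribution $\sigma$, let
$\mom(\sigma)$ be the vector of its moments $\sigma(x_1^ax_2^b)$,
$1\le a+b\le q+1$. Let $Y$ be the space of such vectors. Put
$$
W(z)=\frac{(|z|^2,z_1,z_2,1)}{|z|^3},\qquad
\J f=\Bigl(f,\frac{\partial_2f}{ik},-\frac{\partial_1f}{ik},
-\frac{\Delta f}{k^2}\Bigr).
$$
Differentiating $K(z)=e^{ik\arg z}/|z|$, we get
$|\nabla^nK(z)|\le C_nk^n|z|^{-n-1}$ and, locally uniformly for $z\ne0$,
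\begin{equation}\label{jet}
\J K(z)=e^{ik\arg z}\,W(z)+O(1/k).
\end{equation}
For large $k$ the factors $e^{ik\arg z}$ can be prescribed almost
freely. We first find a good choice for them.

\begin{lem}\label{heavy}
For every large odd $d$ there is $\rho\in(1,2)$ with the following
property. For $j\in\mathbb Z/2d\mathbb Z$ let $\rho_j=1$ if $j$ is even
and $\rho_j=\rho$ if $j$ is odd. Let
$\zeta_j=\frac14\rho_je^{i\pi j/d}$, and let the weights $w_j$ be
proportional to $\sqrt{\rho_j}$, with sum $1$. Then there are
unimodular numbers $u_{ij}=-u_{ji}$, $i\ne j$, such that
\begin{equation}\label{balance}
\sum_{j\ne i}w_ju_{ij}W(\zeta_i-\zeta_j)=0\quad\text{for every }i.
\end{equation}
\end{lem}

\begin{proof}
Condition \eqref{balance} says that
$\sum_{j\neq i}w_ju_{ij}|\zeta_i-\zeta_j|^{-3}f(\zeta_j)=0$ for the four
functions $f=1,x_1,|x|^2,x_2$. To check it we may drop the factor
$\frac14$ and rotate $\zeta_i$ to the positive real axis. On each of the
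two circles the first three functions are then linear combinations of
$1$ and the cosine of the argument.

Write $\varphi_j=\pi j/d$ for $-d<j\le d$. For even $j\ne0$ we set
$u_{i,i+j}=-\sgn j$. Then the circle containing $\zeta_i$ contributes
nothing for the first three functions. For odd $j$ we set
$u_{i,i+j}=v_j$ if $i$ is even and $u_{i,i+j}=-v_{-j}$ if $i$ is odd.
Here $v_j=\sgn j$ for $|j|\le d-6$ and
$$
v_{\pm d}=\sqrt{-1},\quad
v_{\pm(d-2)}=\pm\sqrt{1-\alpha^2}+\alpha\sqrt{-1},\quad
v_{\pm(d-4)}=\pm\sqrt{1-\beta^2}+\beta\sqrt{-1}.
$$
Put $e_j=|1-\rho e^{i\varphi_j}|^{-3}$. The other circle contributes
nothing for the first three functions if
\begin{gather*}
e_d+2\alpha e_{d-2}+2\beta e_{d-4}=0,\\
\alpha e_{d-2}(1-\cos\varphi_2)+\beta e_{d-4}(1-\cos\varphi_4)=0.
\end{gather*}
We define $\alpha$ and $\beta$ by these equations. As $d\to\infty$ they
tend to $-2/3$ and $1/6$, uniformly for $1\le\rho\le2$. So the $v_j$ are
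unimodular for large $d$.

It remains to consider $f=x_2$. For both parities of $i$ the condition
is $\rho^{3/2}\Sigma_1=\Sigma_0$, where
$$
\Sigma_1=\sum_{j\text{ odd}}v_je_j\sin\varphi_j,\qquad
\Sigma_0=\sum_{j\ne0\text{ even}}
\frac{|\sin\varphi_j|}{|1-e^{i\varphi_j}|^3}.
$$
The sum $\Sigma_1$ is real and continuous in $\rho$. As $d\to\infty$ we
have $d^{-2}\Sigma_0\to1/12$, while $d^{-2}\Sigma_1$ tends to $1/4$ if
$\rho=1$ and to $0$ if $\rho=2$. Hence a suitable $\rho$ exists.
\end{proof}

We fix such a configuration with $d>q+1$. Let $|y|<1/100$ and let
$u=(u_j)$ be a vector of $2d$ unimodular numbers. Put
$c_j=w_ju_j/|y-\zeta_j|$. We call $(y,u)$ a \emph{trap} if
$\sum_jc_j=0$ and the real linear map
$$
L(\xi)=-i\sum_jc_j\,\bigl(\xi\cdot\nabla\arg(y-\zeta_j)\bigr),
\qquad\xi\in\R^2,
$$
is invertible. If $(y,u)$ is a trap, so is $(y,-u)$. Rotation of $y$ by
$2\pi/d$, with the corresponding permutation of the $u_j$, also
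preserves traps.

Let $X$ be the quotient of $(\C^4)^{2d}$ by the subspace of vectors all
of whose $2d$ entries equal the same $(c,0,0,0)$, $c\in\C$.

\begin{lem}\label{span}
There is a finite set of traps $(y_g,u^g)$, $g=1,\dots,G$, invariant
under these two operations, such that
$$
\Lambda(t)=\sum_gt_g\Bigl(\bigl(u^g_jW(\zeta_j-y_g)\bigr)_j,\
\mom(\delta_{y_g})\Bigr)
$$
maps $\{t\in\R^G:\sum_gt_g=0\}$ onto $X\times Y$.
\end{lem}

\begin{proof}
Call $y$, $|y|<1/100$, generic if it lies on no circle or line through
three of the $\zeta_j$. Fix a generic $y$ and a set $I$ of three
indices. The ratios of the lengths $w_j/|y-\zeta_j|$ are less than $2$.
So we can choose $u$ such that the $c_j$, $j\in I$, are the sides of a
nondegenerate triangle and the remaining $c_j$ also have sum zero.

Split $L=L_1+L_2$ accordingly. The three vectors
$\nabla\arg(y-\zeta_j)$, $j\in I$, do not lie on a line, so
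$\det L_1\ne0$. Conjugating the $u_j$, $j\notin I$, changes the sign of
$\det L_2$, so we may assume that $\det L_1+\det L_2\ne0$. This number
is the mean of the trigonometric polynomial
$\det(e^{i\alpha}L_1+L_2)$. Hence, multiplying the $u_j$, $j\in I$, by
$e^{i\alpha}$, we get a trap for all but finitely many $\alpha$ modulo
$2\pi$. We may also multiply all the $u_j$ by a common unimodular
number.

We claim that the vectors $(u_jW(\zeta_j-y))_j$, taken over all traps,
span $X$ over $\R$. A real linear functional on $X$ has the form
$\operatorname{Re}\sum_j\lambda_j\cdot V_j$, where the first coordinates
of the $\lambda_j\in\C^4$ have sum zero. Suppose that it vanishes on all
these vectors, and put
$$
\gamma_j(y)=w_j^{-1}|y-\zeta_j|\,\lambda_j\cdot W(\zeta_j-y).
$$
The traps just constructed give $\sum_{j\in I}\gamma_jc_j=0$. Starting
from the conjugate triangle we also get
$\sum_{j\in I}\gamma_j\bar c_j=0$. The vectors $(c_j)_{j\in I}$ and
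$(\bar c_j)_{j\in I}$ span the vectors of sum zero in $\C^3$. As $I$ was
arbitrary, $\gamma_j(y)$ is independent of $j$ for generic $y$.

Now $\gamma_j$ is a rational function on $\R^2$ which is smooth outside
$\zeta_j$. It is unbounded near $\zeta_j$ unless the last three
coordinates of $\lambda_j$ vanish. So these coordinates vanish, and the
first coordinates are proportional to $w_j$. Their sum is zero, so they
vanish too. This proves the claim.

Choose finitely many traps whose vectors span $X$, and add more so that
no nonzero polynomial of degree at most $q+1$ vanishes at all their base
points. Close this set under the two operations. Taking sums and
differences over the pairs $(y,\pm u)$ we see that $\Lambda$ is onto.
\end{proof}

We fix these traps. Let $L_g$ be their linear maps and let
$\Lambda^{-1}$ be a linear right inverse of $\Lambda$ with values in
$\{\sum t_g=0\}$. We shall choose small positive constants
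$$\omega,\quad\eta,\quad\kappa,\quad\tau$$
in this order, and then take $k$ large. Let $\nu$ be the average over
all rotations of the probability measure
$$
\sum_j\tilde w_j\delta_{\zeta_j}+\kappa\sum_g\delta_{y_g},\qquad
\tilde w_j=(1-G\kappa)w_j.
$$
This measure is invariant under rotation by $2\pi/d$, and $d>q+1$, so
its moment vector is $\mom(\nu)$.

We now realize the phases. If $\psi$ is a nonconstant real analytic
function near a closed ball $B$ in a Euclidean space, and
$\psi_k\to\psi$ in $C^2$, then $\int_Be^{ik\psi_k}\to0$. This follows by
integrating by parts away from the critical set of $\psi$, which has
measure zero. A nontrivial integer combination of the functions
$\arg(z_i-z_j)$, $i<j$, is nonconstant near the configuration
$(\zeta_j)$. So by Weyl's criterion there are points $z_j=z_j(k)$ such
that, as $k\to\infty$ through odd values,
$$
z_j\to\zeta_j,\qquad e^{ik\arg(z_i-z_j)}\to u_{ij}\quad(i\ne j).
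$$
For the same reason the areas of the sets
$$
\{y\in B(y_g,\eta):\ |e^{ik\arg(z_j-y)}-u_j^g|<\eta\text{ for all }j\}
$$
have positive limits. Hence there is $c_1>0$, depending on $\eta$, such
that for large $k$ we can choose $S=\lfloor c_1k^2\rfloor$ points from
each of these sets, with all mutual distances among the $GS$ points at
least $1/k$. We call the points chosen from the $g$-th set the
\emph{sites of type $g$}.

The parameters of this section are
\begin{equation}\label{par1}
\begin{gathered}
t\in\R^G\quad\text{with}\quad\sum_gt_g=G\kappa,\quad
|t_g-\kappa|\le\kappa/2,\\
\xi_p\in B(0,\omega)\quad\text{for each site }p.
\end{gathered}
\end{equation}
Consider any probability measure $\sigma=\sum_j\sigma_j+\sum_p\sigma_p$
of the following form. The measure $\sigma_j$ has mass $\tilde w_j$ and
is carried by $B(z_j,k^{-2})$. For a site $p$ of type $g$, the measure
$\sigma_p$ has mass $t_g/S$ and is carried by $B(p+\xi_p/k,\,t_g/S)$.
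Let $E$ be a smooth complex function on $B(0,1)$ with
$|\nabla E|\le\tau$ and $|\nabla^2E|\le\tau$. Put $E_0=E-\int E\,d\sigma$
and
\begin{equation}\label{forces}
F_j=E_0+K(\sigma-\sigma_j),\qquad
\Phi_p=\frac S{t_g}\int\bigl(E_0+K(\sigma-\sigma_p)\bigr)\,d\sigma_p.
\end{equation}
Let $V_j$ be the vector $\J F_j(z_j)$ with its first coordinate replaced
by $\tilde w_j^{-1}\int F_j\,d\sigma_j$. Let $V\in X$ be the class of
$(V_j)$.

\begin{lem}\label{molecule}
We can choose $\omega,\eta,\kappa,\tau$ so that the following holds for
all large odd $k$. Let $t,\xi,\sigma,E$ be as above, and let $V^*\in X$
and $\mom^*\in Y$ satisfy $|V^*|\le\tau$ and
$|\mom^*-\mom(\nu)|\le\tau$. Then
\begin{equation}\label{update1}
t'=t-\Lambda^{-1}\bigl(V-V^*,\ \mom(\sigma)-\mom^*\bigr),\qquad
\xi_p'=\xi_p-L_g^{-1}\Phi_p
\end{equation}
again satisfy \eqref{par1}. Here $g$ is the type of $p$.
\end{lem}

\begin{proof}
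The constants in the $O$-terms depend only on the configuration and the
traps, and $o(1)$ refers to $k\to\infty$. We take $\omega<1/10$. The
radii of the discs carrying the $\sigma_j$ and $\sigma_p$ are $o(1/k)$.

The field of $\sum_j\sigma_j$ on $\spt\sigma_p$ is
$L_g\xi_p+O(\omega^2+\eta+\kappa)+o(1)$, by the definition of a trap and
Taylor's formula for the phases. The $n$-th nearest of the other
measures $\sigma_{p'}$ is at distance at least $c\sqrt n/k$. So their
total field is $O(\kappa k/\sqrt S)=O(\kappa/\sqrt{c_1})$. Hence
$$
\xi_p'=O(\omega^2+\eta+\kappa+\kappa/\sqrt{c_1}+\tau)+o(1).
$$

By \eqref{jet} and \eqref{balance}, the measures $\sigma_i$, $i\ne j$,
contribute $o(1)$ to $V_j$. The sites of type $g$ contribute
$t_gu_j^gW(\zeta_j-y_g)+O(\kappa(\omega+\eta))+o(1)$, and $E_0$
contributes $O(\tau)$. Since the traps come in pairs $(y,\pm u)$, we
have $\sum_gu_j^gW(\zeta_j-y_g)=0$. The moments are estimated in the
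same way. With $\bar t=(\kappa,\dots,\kappa)$ we obtain
$$
\bigl(V,\ \mom(\sigma)-\mom(\nu)\bigr)
=\Lambda(t-\bar t)+O(\kappa(\omega+\eta)+\tau)+o(1).
$$

We now restrict $t$ in \eqref{par1} to those vectors for which
$t-\bar t$ lies in the range of $\Lambda^{-1}$, and we keep this
restriction in the rest of the paper. The restricted set is compact and
convex, $t'-\bar t$ lies in that range whenever $t-\bar t$ does, and
$\Lambda^{-1}\Lambda(t-\bar t)=t-\bar t$. Thus
$$
t'-\bar t=O(\kappa(\omega+\eta)+\tau)+o(1).
$$
Choosing $\omega,\eta,\kappa,\tau$ small in this order, we get
$|\xi_p'|\le\omega$ and $|t_g'-\kappa|\le\kappa/2$ for large $k$.
\end{proof}

Now $\omega,\eta,\kappa,\tau$ and $\nu$ are fixed. The mass $m$ of
$\sigma_p$ is at most $Ck^{-2}$, and the masses of the $\sigma_{p'}$
differ by a factor of at most $3$. Therefore, on the disc carrying
$\sigma_p$ and for $1\le n\le q+2$,
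$$
m^n|\nabla^nK(\sigma-\sigma_p)|\le
Cm^nk^n\bigl(1+mk^{n+1}\log k\bigr)\le\frac{C\log k}k,
$$
with $C$ independent of $k$. We choose $k_0$ so large that for
$k\ge k_0$ Lemma~\ref{molecule} holds, $m\le1/(100k)$, and
\begin{equation}\label{light}
m^n\bigl(\tau+|\nabla^nK(\sigma-\sigma_p)|\bigr)\le\tau,
\qquad1\le n\le q+2,
\end{equation}
on the disc carrying $\sigma_p$.

\section{Rings}

We fix $k=2l+1\ge k_0$ with $l$ odd. We shall choose a small
$\gamma>0$ and then a large odd integer $N$. From now on the constants
$C$, $c$ and those in the $O$-terms may depend on $k$, but not on
$\gamma$ or $N$. Put
$$
\Theta=N^{9/10},\qquad r_0=N^{-1/20}.
$$
For a disc $D$, let $\bar\nu_D$ be the image of $\nu$ under the
translation and dilation taking $B(0,1)$ to $D$. We write
$D_0=B(0,r_0)$.

Let $P(x)=\frac1{l!}\frac{d^l}{dx^l}\bigl(x^l(1-x)^l\bigr)$ be the
shifted Legendre polynomial. Then $P(0)=1$, $P(1)=-1$ and $|P|\le1$ on
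$[0,1]$. Since $K(z)=z^l/\bar z^{\,l+1}$, expansion in power series
gives
\begin{equation}\label{circle}
\frac1{2\pi}\int_0^{2\pi}K(z-ae^{i\varphi})\,d\varphi=
\begin{cases}0,&|z|<a,\\ K(z)P(a^2/|z|^2),&|z|>a.\end{cases}
\end{equation}
In the first case only positive powers of $e^{i\varphi}$ occur. In the
second the constant term is
$K(z)\sum_n(-1)^n\binom ln\binom{l+n}n(a/|z|)^{2n}$. In particular
$$
K\bar\nu_{D_0}(z)=K(z)G_0(|z|)\quad\text{for }|z|\ge1/2,
$$
where $G_0(a)=\int P(|x|^2/a^2)\,d\bar\nu_{D_0}x=1+O(r_0^2)$.

Consider a regular $N$-gon centred at the origin, with side $\ell$. Put
a copy of $\nu$ of mass $1/N$ on the disc of radius $\gamma\ell$ about
each vertex. By symmetry, the mean over the copy at the vertex $z$ of
the field of the other copies is
\begin{equation}\label{self}
-\chi K(z),
\end{equation}
where $\chi$ is real and depends only on $k,\gamma,N$. For point masses
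we would have
$$
-\chi=\frac{(-1)^l}{2N}\sum_{h=1}^{N-1}\frac{\sin(k\pi h/N)}{\sin(\pi h/N)}
=-\frac{N-k}{2N}.
$$
Replacing them by copies of $\nu$ changes this by $O(\gamma^2)$. So we
may assume that $1/3\le\chi\le2/3$.

\begin{lem}\label{radii}
For large $N$ there are radii $1=a_1<\dots<a_J=A$ and masses
$m_1,\dots,m_J\ge1$ with the following properties. Put
$$
G_j(a)=G_0(a)+\sum_{1\le i\le j}m_iP(a_i^2/a^2),\qquad
M_j=1+\sum_{1\le i\le j}m_i,\qquad M=M_J.
$$
Then
\begin{gather}
G_{j-1}(a_j)=\chi m_j,\label{equil}\\
ca_j\le m_j\le3a_j,\qquad a_{j+1}-a_j\ge ca_{j+1}/\Theta,\qquad
M_j\le2\Theta a_j,\label{gaps}\\
\Theta A\le M\le C\Theta^3.\label{size}
\end{gather}
\end{lem}

\begin{proof}
Let $p=\frac12\int_0^1P(x)x^{-1/4}\,dx$. Integrating by parts $l$ times
we see that $p>0$, and clearly $p<1$. Put $a_1=1$ and
$m_1=G_0(1)/\chi\in[1,3]$. Having defined $a_j$, put
$$
m_{j+1}=\max(m_1,\,pa_j/8),
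$$
and let $a_{j+1}$ be the smallest $a>a_j$ with $G_j(a)=\chi m_{j+1}$.

To see that it exists, we first prove that
\begin{equation}\label{growth}
M_j\ge\tfrac34\,p\,a_j^{3/2}.
\end{equation}
Let $g(a)=\sum m_iP(a_i^2/a^2)$, the sum being over $i\le j$ with
$a_i<a$. If $a_i<a<a_{i+1}$ with $i<j$, then $G_i(a)<\chi m_{i+1}$,
because $G_i(a_i)=(\chi-1)m_i<0$. So for such $a$ and large $N$,
$$
g(a)\le G_0(1)-G_0(a)+pa/8\le pa/4.
$$
For $a>a_j$ we have $g(a)\le M_j$. Hence
$$
p\le p\sum_{i\le j}m_ia_i^{-3/2}=\int_1^\infty g(a)a^{-5/2}\,da
\le\frac p2+\frac23M_ja_j^{-3/2},
$$
which is \eqref{growth}.

It follows that $m_{j+1}\le M_j$. Now $G_j(a_j)\le-m_j/3$, while
$G_j(Ca_j)\ge\frac9{10}M_j>\chi m_{j+1}$ for a suitable $C$. So
$a_{j+1}$ exists and $a_{j+1}\le Ca_j$. This gives $ca_j\le m_j\le3a_j$.

By \eqref{growth} and $M_j\ge j$, we have $M_j/a_j\to\infty$. Let $J$ be
the first index with $M_J\ge\Theta a_J$. Then
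$M_J\le2M_{J-1}\le2\Theta a_J$, and \eqref{growth} gives
$A\le C\Theta^2$ and \eqref{size}. Finally, if $j<J$ and $a\ge a_j$,
then $|G_j'(a)|\le CM_j/a_j\le C\Theta$. Thus
$a_{j+1}-a_j\ge cm_j/\Theta$.
\end{proof}

The parameters of this section are complex numbers
\begin{equation}\label{par2}
|b_j|\le a_jN^{-2},\qquad|s_{j,h}|\le s_0:=\gamma^{q+3/2},
\end{equation}
where $1\le j\le J$ and $h\in\mathbb Z/N\mathbb Z$. Put
$$
z_{j,h}=b_j+a_je^{2\pi ih/N},\qquad\ell_j=2a_j\sin(\pi/N),\qquad
D_{j,h}=B(z_{j,h},\gamma\ell_j).
$$
The discs $D_{j,h}$ with fixed $j$ form the $j$-th \emph{ring}. The
rings together with $D_0$ form the \emph{cluster}. We assign to its discs
the masses $m(D_0)=1$ and $m(D_{j,h})=m_j/N$. By \eqref{gaps}, the
distance between the annuli occupied by the $i$-th and $j$-th rings is
at least $c\max(a_i,a_j)/\Theta$. For small $\gamma$ and large $N$ the
discs $5D$ are pairwise disjoint and lie in $B(0,2A)$.

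In the rest of this section $\beta$ is any positive measure carried by
the cluster with $\beta(D)=m(D)$ for each of its discs. Moreover, $F$ is
any smooth complex function on $B(0,2A)$ with
\begin{equation}\label{outer}
|\nabla^nF|\le Cr_0^{-n-1}M^{-n},\qquad1\le n\le q+2.
\end{equation}
We write $F_D=F+K(\beta|_{\C\setminus D})$.

\begin{lem}\label{small}
If $\gamma$ is small and $N$ is large, then on each disc $D$ of the
cluster, of radius $r$,
$$
\frac{r^{n+1}}{m(D)}\,|\nabla^nF_D|\le\tau,\qquad1\le n\le q+2.
$$
\end{lem}

\begin{proof}
Let $D=D_{j,h}$. By \eqref{gaps},
$\beta(B(z_{j,h},R))\le C(R+\Theta R^2/a_j)$ for $\ell_j\le R\le a_j/2$,
and $\beta(B(z_{j,h},R))\le C\Theta R$ for larger $R$. So for $z\in D$,
$$
\int_{\C\setminus D}\frac{d\beta y}{|z-y|^2}
\le\frac C{\ell_j}+\frac{C\Theta\log N}{a_j}\le\frac C{\ell_j}.
$$
Here $|z-y|\ge\ell_j/2$, and $m(D)\ge c\ell_j$. Hence $\beta$
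contributes at most $C\gamma^2$. The contribution of $F$ is at most
$Cr_0^{-1}(r_0N\Theta)^{-n}$, which tends to zero.

Let $D=D_0$. The part of $\beta$ on the $j$-th ring is obtained from
the uniform measure of mass $m_j$ on $\{|z|=a_j\}$ by moving each point
at most $Ca_j/N$. By \eqref{circle} and \eqref{gaps}, $\beta$
contributes at most $CN^{-1}\sum_jm_ja_j^{-2}\le C\Theta/N$. The
contribution of $F$ is at most $C/M$.
\end{proof}

We shall balance the discs of a ring against each other through the
moments of $\beta$ on them. For real $x\ne0$,
$$
\partial_1^nK(x)=(-1)^nn!\,x^{-n-1},\qquad
\partial_1^{n-1}\partial_2K(x)=ik(-1)^{n-1}n!\,x^{-n-1}.
$$
After a rotation, this shows that there is a real combination
$\alpha_{j,h}$ of derivatives of $\delta_{z_{j,h}}$ of orders $q$ and
$q+1$, linear in $s_{j,h}$, such that
\begin{equation}\label{act}
K\alpha_{j,h}\bigl(z_{j,h}+x(z_{j,h+1}-z_{j,h})\bigr)
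=\frac{s_{j,h}}{2\ell_j}\bigl(x^{-q-1}+x^{-q-2}\bigr),
\qquad x\in\R\setminus\{0\}.
\end{equation}
Its coefficients of order $n$ are $O(s_0\ell_j^n)$. As $q$ is odd, the
right side equals $s_{j,h}/\ell_j$ at $x=1$ and vanishes at $x=-1$.

Write $\alpha_D=\alpha_{j,h}$ for $D=D_{j,h}$, and $\alpha_{D_0}=0$. The
moments of $\bar\nu_D+\alpha_D$ of order at most $q+1$ are the
\emph{prescribed moments} of $D$. After rescaling $D$ to the unit disc
they form a vector $\mom^*_D\in Y$ with
\begin{equation}\label{range}
|\mom^*_D-\mom(\nu)|\le Cs_0\gamma^{-q-1}=C\gamma^{1/2}\le\tau.
\end{equation}

The rings as wholes will be balanced by a weak linear outer field
$\lambda z$, where
$$\lambda=N^{-3/20}/M.$$

\begin{lem}\label{cluster}
Let $\gamma$ be small and $N$ large. To each $(b,s,\beta,F)$ as above we
can assign new parameters $(b',s')$ satisfying \eqref{par2},
continuously with respect to weak convergence of $\beta$ and
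$C^{q+2}$ convergence of $F$, so that the following holds. Suppose that
\begin{enumerate}
\item[(i)] $(b',s')=(b,s)$,
\item[(ii)] $\beta|_D/m(D)$ has the prescribed moments for every $D$,
\item[(iii)] the differential of $F$ at $0$ is $z\mapsto\lambda z$, and
$\Delta F(0)=0$.
\end{enumerate}
Then $m(D)^{-1}\int_DF_D\,d\beta$ is the same for all discs $D$ of the
cluster.
\end{lem}

\begin{proof}
We first modify the data so that (ii) and (iii) hold. Let $F^\sharp$ be
obtained from $F$ by replacing its linear part at $0$ with $\lambda z$
and subtracting $\frac14\Delta F(0)|z|^2$. It satisfies \eqref{outer}
for $n\ge2$. Let $\nu_D$ be $\beta|_D/m(D)$ plus that combination of
derivatives of orders $1,\dots,q+1$ of the point mass at the centre of
$D$ which gives it the prescribed moments. By Taylor's formula,
\begin{equation}\label{rem}
\nu_D=\bar\nu_D+\alpha_D+R_D,\qquad
|R_D(f)|\le Cr^{q+2}\sup_D|\nabla^{q+2}f|,
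\end{equation}
where $r$ is the radius of $D$. In particular
$|\nu_D(f)|\le C\max_{n\le q+2}r^n\sup_D|\nabla^nf|$. Put
$$
\Psi_D=\nu_D\Bigl(F^\sharp+\sum_{D'\ne D}m(D')K\nu_{D'}\Bigr).
$$
Under (ii) and (iii) this is the mean appearing in the lemma. So it is
enough to define $(b',s')$ in such a way that (i) makes all the $\Psi_D$
equal. We use the subscripts $j,h$ and $0$ for $D_{j,h}$ and $D_0$.

\emph{Replacing rings by circles.} Let $\pi_j$ be the average of
$\bar\nu_{j,0}$ over the rotations about $b_j$. Suppose that
$\ell_j\le R\le a_j$ and that $|\nabla^nf|\le BR^{-n}$,
$1\le n\le q+2$, on the annulus swept out by $D_{j,0}$. Then
\begin{equation}\label{quad}
\Bigl|\frac1N\sum_h\nu_{j,h}(f)-\pi_j(f)\Bigr|\le CB(\ell_j/R)^q.
\end{equation}
This follows from \eqref{rem}, the bound on the coefficients of
$\alpha_{j,h}$, and the fact that the $N$-point trapezoidal rule for the
mean of a periodic function $g$ has error at most
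$CN^{-q}\sup|g^{(q)}|$.

Let $D$ be a disc outside the $i$-th ring. We apply \eqref{quad} on that
ring to $f(y)=\nu_D(K(\cdot-y))$, with $R=ca_i/\Theta$ and $B=C/R$. We
find that replacing the $i$-th ring by $m_i\pi_i$ changes $\Psi_D$ by at
most $C\Theta(\Theta/N)^q$. There are at most $M\le C\Theta^3$ rings. If
$D\ne D_0$, replacing $\nu_0$ by $\bar\nu_0$ changes $\Psi_D$ by at most
$Cr_0^{q+2}$. The total change is $O(N^{-10})$. By \eqref{circle},
$K\pi_i=0$ inside the $i$-th ring. Thus, with
$H_j=K\bar\nu_0+\sum_{i<j}m_iK\pi_i$,
\begin{equation}\label{psi}
\begin{split}
\Psi_0&=\nu_0(F^\sharp)+O(N^{-10}),\\
\Psi_{j,h}&=\nu_{j,h}(F^\sharp+H_j)
+\frac{m_j}N\sum_{h'\ne h}\nu_{j,h}(K\nu_{j,h'})+O(N^{-10}).
\end{split}
\end{equation}

Near the $j$-th ring, $K\pi_i$ with $i<j$ is an average of translates of
the function $K(z)P(a_i^2/|z|^2)$. The derivatives of order $n$ of this
function are $O(a_j^{-n-1})$ in the whole region $|z|\ge a_j/2$. Hence
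$|\nabla^nH_j|\le C\Theta a_j^{-n}$ near the $j$-th ring. Since $\nu$
has zero first moments, $|b_i|\le a_jN^{-2}$ and $\ell_i\le Ca_j/N$ for
$i\le j$, we also get
\begin{equation}\label{inner}
\nu_{j,h}(H_j)=G_{j-1}(a_j)K(z_{j,h}-b_j)+O(\Theta N^{-2}).
\end{equation}

\emph{Definition of $b'$.} Let $\bar\Psi_j=\frac1N\sum_h\Psi_{j,h}$. In
this mean the terms coming from the $j$-th ring cancel, because $K$ is
odd. Moreover, $\pi_j(H_j)=0$, because $K$ is odd and $K\pi_j$ vanishes
on the supports of $\bar\nu_0$ and of $\pi_i$, $i<j$. By \eqref{quad}
and \eqref{psi},
$$
\bar\Psi_j-\Psi_0=\pi_j(F^\sharp)-\bar\nu_0(F^\sharp)+O(N^{-10}).
$$
The measure $\pi_j$ is radial about $b_j$, and $\bar\nu_0$ is radial
about $0$. We expand $F^\sharp$ about these points and use
$\Delta F^\sharp(0)=0$. With $B_n=r_0^{-n-1}M^{-n}$ this gives
$$
\bar\Psi_j-\Psi_0=\lambda b_j
+O\bigl(|b_j|^2B_2+a_j^2|b_j|B_3+a_j^4B_4+N^{-10}\bigr).
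$$
Recall that $a_j/M\le N^{-0.9}$ and $M\le CN^{2.7}$. After division by
$\lambda a_jN^{-2}$, the four error terms are at most constant multiples
of $N^{-2.6}$, $N^{-1.45}$, $N^{-0.3}$ and $N^{-5}$, respectively. So
for large $N$,
$$
b_j'=b_j-\lambda^{-1}(\bar\Psi_j-\Psi_0)
$$
satisfies \eqref{par2}. If $b_j'=b_j$, then $\bar\Psi_j=\Psi_0$.

\emph{Definition of $s'$.} Fix $j$ and omit it from double subscripts.
Let $|h-h'|$ denote cyclic distance. By \eqref{rem}, and since $\nu$ has
zero first moments,
\begin{equation}\label{pair}
\nu_h(K\nu_{h'})=\bar\nu_h(K\bar\nu_{h'})+K\alpha_{h'}(z_h)
-K\alpha_h(z_{h'})+\ell_j^{-1}\varrho_{hh'},
\end{equation}
where $\varrho_{hh'}=-\varrho_{h'h}$ and
$$
|\varrho_{hh'}|\le C(\gamma^{q+2}+s_0\gamma^2+s_0^2)|h-h'|^{-q-3}
\le C\gamma^{q+2}|h-h'|^{-q-3}.
$$
By \eqref{self} and \eqref{equil}, the first terms on the right of
\eqref{pair} cancel the main term of \eqref{inner} in \eqref{psi}. Also
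$$
\nu_h(F^\sharp)=F(0)+O(\lambda A+A^2B_2)=F(0)+O(N^{-21/20}).
$$
Put $\theta_j=m_j/(N\ell_j)\ge c$. We conclude that
\begin{equation}\label{local}
\frac{\Psi_h-\bar\Psi_j}{\theta_j}=e_h+\sum_{h'\ne h}
\bigl(\ell_jK\alpha_{h'}(z_h)-\ell_jK\alpha_h(z_{h'})
+\varrho_{hh'}\bigr),
\end{equation}
where $\sum_he_h=0$ and $|e_h|\le CN^{-21/20}$.

We write the right side as $\psi_{h-1}-\psi_h$, where $\psi_h$ is
attached to the edge from $h$ to $h+1$. A \emph{transfer} of $v$ from
$h$ to $h+x$, $0<|x|<N/2$, is the function equal to $v$ at $h+x$, to
$-v$ at $h$, and to $0$ elsewhere. It is represented by putting
$v\sgn x$ on the $|x|$ edges between these indices. The sum in
\eqref{local} consists of the transfers of $\ell_jK\alpha_h(z_{h+x})$
from $h$ to $h+x$, for all $h$ and $x$, and the transfers of
$\varrho_{h+x,h}$ from $h$ to $h+x$, for all $h$ and $x>0$. We represent
$e$ by putting $-(e_1+\dots+e_h)$ on the $h$-th edge. Let $\psi$ be the
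sum of all these representations.

By \eqref{act}, $\ell_jK\alpha_h(z_{h+1})=s_h$. For each fixed $x$, as
$N\to\infty$,
$$
\ell_jK\alpha_h(z_{h+x})=\tfrac12s_h(x^{-q-1}+x^{-q-2})+o(s_0),
$$
and the left side is always $O(s_0|x|^{-q-1})$. For a given $x$, each
edge lies between $h$ and $h+x$ for exactly $|x|$ values of $h$. Hence
$$
|\psi_h-s_h|\le s_0\Bigl(2\sum_{x\ge2}x^{-q}+o(1)\Bigr)
+C\gamma^{q+2}+CN^{-1/20}\le s_0,
$$
if we first take $\gamma$ small and then $N$ large. So
$s_h'=s_h-\psi_h$ satisfies \eqref{par2}. If $s'=s$, then $\psi=0$ and
$\Psi_{j,h}=\bar\Psi_j$ for all $h$.

The continuity of $(b',s')$ is clear from the formulas.
\end{proof}

\section{A family of Cantor sets}

A \emph{cell} is a disc $Q=B(z_Q,r_Q)$ together with a mass $m_Q$. Its
density is $\theta_Q=m_Q/r_Q$. The \emph{coordinates of $Q$} are those
in which $Q$ is the unit disc and has mass $1$. The first cell is the
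unit disc with mass $1$.

To each cell we attach parameters $t,\xi$ as in Section~2 and, for each
of the $2d$ heavy points $z_i$, parameters $b,s$ as in \eqref{par2}. In
the coordinates of $Q$, the children of $Q$ are the following.
\begin{itemize}
\item For each site $p$, of type $g$, there is a \emph{light child}. It
has centre $p+\xi_p/k$, mass $t_g/S$ and radius $\theta_Qt_g/S$.
\item For each heavy point $z_i$ we take the discs of a copy of the
cluster centred at $z_i$. In this copy masses are multiplied by
$\tilde w_i/M$ and lengths by
$$
\varepsilon_i=\frac{\theta_Q\tilde w_i}{Mr_0}.
$$
\end{itemize}
The masses of the children add up to $m_Q$. In the original coordinates,
the light children and the copies of $D_0$ have density $1$. A copy of
$D_{j,h}$ has density $r_0m_j/(N\gamma\ell_j)$. So for large $N$ every
cell satisfies
\begin{equation}\label{dens}
cr_0\le\theta_Q\le1.
\end{equation}
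It follows that $2A\varepsilon_i\le2N^{-17/20}\le k^{-2}$. Hence the
discs $5Q'$, where $Q'$ runs over the children of $Q$, are disjoint and
contained in $Q$.

The tree of cells does not depend on the parameters. Let $\Omega$ be the
product, over this tree, of all the parameter sets. It is a compact
convex subset of a countable product of lines. Each point of $\Omega$
determines a Cantor set and a probability measure $\mu$ on it with
$\mu(Q)=m_Q$ for every cell. We have
\begin{equation}\label{sep}
\spt\mu\cap5Q\subset Q.
\end{equation}
Let $\mu_Q$ be $\mu|_Q$ in the coordinates of $Q$. The outer field in
these coordinates is
$$
E_Q(z)=\theta_Q^{-1}K(\mu|_{\C\setminus Q})(z_Q+r_Qz),\qquad|z|\le1.
$$
Each cell depends continuously on finitely many parameters, and the
radii decrease geometrically. So $\mu_Q$ and $E_Q$ are continuous on
$\Omega$, in the weak and $C^{q+2}$ topologies respectively.

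The measure $\mu_Q$ has the form of the measure $\sigma$ of Section~2.
Let $F_i$ be as in \eqref{forces}, with $\sigma=\mu_Q$ and $E=E_Q$. In
the coordinates of the $i$-th cluster this field becomes
\begin{equation}\label{rescaled}
F_{Q,i}(z)=\frac{\theta_Q}{r_0}F_i(z_i+\varepsilon_iz).
\end{equation}

\begin{lem}\label{apriori}
At every point of $\Omega$ and for every cell $Q$, we have
$|\nabla^nE_Q|\le\tau$ for $1\le n\le q+2$, and the functions $F_{Q,i}$
satisfy \eqref{outer}.
\end{lem}

\begin{proof}
For the first cell $E_Q=0$. Suppose that the bound holds for $E_Q$. The
other clusters and the light children are at distance at least $c$ from
$z_i$. So $|\nabla^nF_i|\le C$ on $B(z_i,k^{-2})$, and \eqref{outer}
follows from \eqref{rescaled} and $\theta_Q\le1$.

Let $Q'$ be a child with radius $r$ and mass $m$ in the coordinates of
$Q$. Passing to the coordinates of $Q'$ multiplies the $n$-th
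derivatives of a field by $r^{n+1}/m$. For a light child this factor is
at most $m^n$, and the bound for $E_{Q'}$ follows from \eqref{light}.
For the other children it is Lemma~\ref{small}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{pv}}

We define a map of $\Omega$ into itself. Let $Q$ be a cell. If $Q$ is
the copy of a disc $D$ in one of the clusters of its parent, let
$\mom^*=\mom_D^*$. Otherwise let $\mom^*=\mom(\nu)$. By \eqref{range},
$|\mom^*-\mom(\nu)|\le\tau$. Put
$$
\lambda_i=\frac{\lambda r_0}{\theta_Q\varepsilon_i}
=\frac{\lambda Mr_0^2}{\theta_Q^2\tilde w_i}.
$$
Let $V_i^*$ be the value at $0$ of $\J$ applied to $z\mapsto\lambda_iz$,
and let $V^*\in X$ be the class of $(V_i^*)$. By \eqref{dens},
$\lambda_i\le CN^{-3/20}$, so $|V^*|\le\tau$ for large $N$. We now fix
$\gamma$ and $N$.

We replace the parameters $t,\xi$ of $Q$ by the $t',\xi'$ of
\eqref{update1}, with $\sigma=\mu_Q$ and $E=E_Q$. We replace the
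parameters $b,s$ of the $i$-th cluster of $Q$ by the $b',s'$ of
Lemma~\ref{cluster}. Here $F=F_{Q,i}$, and $\beta$ is the restriction of
$\mu$ to the cluster, in the coordinates of the cluster. Both steps are
justified by Lemma~\ref{apriori}. Doing this for all cells we get a
continuous map of $\Omega$ into itself. By the Schauder--Tychonoff
theorem it has a fixed point. Let $\mu$ be the corresponding measure.

At the fixed point every cell satisfies
$$
\Phi_p=0\ \text{ for all sites }p,\qquad V=V^*,\qquad
\mom(\mu_Q)=\mom^*.
$$
The equation $V=V^*$ in $X$ says two things. First, the differential of
$F_i$ at $z_i$ is $z\mapsto\lambda_iz$ and $\Delta F_i(z_i)=0$. Second,
the mean of $F_i$ over the $i$-th cluster is independent of $i$. By the
first statement and \eqref{rescaled}, every cluster satisfies
condition~(iii) of Lemma~\ref{cluster}. The moment equations for its
discs give (ii), and (i) holds because we are at a fixed point.

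We claim that for every cell $Q$,
\begin{equation}\label{zero}
\int_QK(\mu|_{\C\setminus Q})\,d\mu=0.
\end{equation}
This is trivial for the first cell. Suppose that it holds for $Q$. Then
$E_0=E_Q$ in \eqref{forces}, so the equations $\Phi_p=0$ give
\eqref{zero} for the light children. Since $K$ is odd, the left side of
\eqref{zero} is additive over finite disjoint unions of cells. Its
values on the $2d$ clusters of $Q$ therefore have sum zero. They are
proportional to the masses of the clusters, so each of them is zero. By
Lemma~\ref{cluster} the same argument applies to the discs within a
cluster. This proves \eqref{zero}.

By \eqref{zero}, \eqref{dens} and Lemma~\ref{apriori},
\begin{equation}\label{bounded}
|K(\mu|_{\C\setminus Q})|\le C\quad\text{on }Q.
\end{equation}

From here on constants may also depend on $\gamma$ and $N$. The radius
of a child is at least a fixed multiple of the radius of its parent.
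Let $x\in\spt\mu$ and $0<r\le1$, and let $Q$ be the smallest cell with
$x\in Q$ and $r_Q\ge r$. Then $r_Q\le Cr$, and
$\spt\mu\cap B(x,r)\subset Q$ by \eqref{sep}. So $\mu(B(x,r))\le Cr$.
The child of $Q$ containing $x$ lies in $B(x,2r)$, so
$\mu(B(x,2r))\ge cr$ by \eqref{dens}. Thus $\mu$ is regular. With the
same $Q$, \eqref{bounded} gives
$$
|T_r1(x)|\le|K(\mu|_{\C\setminus Q})(x)|+\mu(Q)/r\le C.
$$
For $r>1$ we have $|T_r1(x)|\le1$. So $T^*1$ is bounded on $\spt\mu$.

We now use the $T(1)$ theorem, with Cotlar's inequality, in the
following form, see \cite{C} or \cite{T}. If $\mu$ is regular, $K$ is an
antisymmetric standard Calder\'on--Zygmund kernel, and the functions
$T_\epsilon1$ are uniformly bounded on $\spt\mu$, then $T^*$ is bounded
in $L^2(\mu)$. This applies to our measure.

If $x\in\spt\mu$ and $Q$ is a cell containing $x$, then
$\mu(B(x,4r_Q))=\mu(B(x,2r_Q))$ by \eqref{sep}. So $\mu(B(x,r))/r$ has
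no positive finite limit as $r\to0$. A regular measure is comparable to
length on its support. Hence such a limit exists almost everywhere on
the intersection of $\spt\mu$ with any rectifiable curve, see \cite{M1}.
Therefore $\spt\mu$ is purely unrectifiable, and Theorem~\ref{main} is
proved.

For Theorem~\ref{pv}, note that by antisymmetry, \eqref{sep} and
\eqref{zero}, we have $\int_QT_\epsilon1\,d\mu=0$ for $\epsilon<r_Q$.
Hence $\int_QT1\,d\mu=0$ for every cell, and $T1=0$. The statement about
the averages follows from \eqref{averages}.

Suppose that $T_\epsilon1$ converges at every point of a compact set $Z$
with $\mu(Z)>0$. Let $f$ be the characteristic function of
$\C\setminus Z$ and $f_n$ that of $\{x:\dist(x,Z)>1/n\}$. Then
$T_\epsilon f_n$ converges on $Z$, and $f_n\to f$ in $L^2(\mu)$. Since
$T^*$ is bounded, $T_\epsilon f$ converges almost everywhere on $Z$. So
the measure $\mu|_Z$ has principal values almost everywhere. By
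\cite[Theorem~1.1]{JM}, a finite measure with positive and finite upper
$1$-density almost everywhere, for which the principal values of
\eqref{kernel} exist almost everywhere, is carried by countably many
rectifiable curves. (For $\mu|_Z$ the earlier result of \cite{H1} is
enough.) This contradicts the pure unrectifiability of $\spt\mu$, and
Theorem~\ref{pv} is proved.

\section{Remarks on rectifiability}

For $k=1$ no compactly supported regular measure can have $T1=0$. Indeed,
antisymmetry gives
$$
\operatorname{Re}\int\bar x\,T1(x)\,d\mu x
=\frac12\iint\cos\bigl((k-1)\arg(x-y)\bigr)\,d\mu x\,d\mu y,
$$
which is positive if $k=1$. Theorem~\ref{main} shows that the positive
answer to the David--Semmes problem for the Cauchy kernel does not
follow from the kernel being odd, homogeneous, real analytic, free of
zeros and covariant under rotations. It also shows that, even for such
kernels and regular measures, the averages \eqref{averages} cannot be
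replaced by principal values.

We have not computed $k_0$. That $k$ is large was used in Section~2,
both to prescribe the phases and to find enough sites. The condition
$k\equiv3\pmod4$ was used only for the signs of $\chi$ and $P(1)$, which
allow a ring to be balanced by the mass inside it. We have not treated
small $k$ or $k\equiv1\pmod4$. In particular, the construction does not
apply to $k=3$, the case for which Jaye and Nazarov stated their
problem. Nor does it address the question of whether boundedness of the
Riesz transforms implies the existence of principal values for measures
which are not regular.

\end{document}
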